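\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\BB}{\mathbb B}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\kB}{\mathcal B}
\newcommand{\kT}{\mathcal T}
\newcommand{\kS}{\mathcal S}
\newcommand{\kE}{\mathcal E}
\newcommand{\kH}{\mathcal H}
\newcommand{\Da}{D_{\rm alg}}
\newcommand{\Dp}{D_{\rm pol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

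\title{Schoenberg matrices, Riesz sequences of exponentials and algebraic curves in $\R^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a separated set $X\subset\R^n$ let $\rho(X)$ be the infimum of the radii of the balls on which the exponentials with frequencies in $X$ form a Riesz sequence. For $n=1$ the theorem of Beurling and Kahane expresses $\rho(X)$ through the density of $X$. For $n\ge2$ the density gives only a lower bound. We prove that in every dimension \emph{$\rho(X)$ is comparable to the density of $X$ along real algebraic curves, counted per unit of degree}, with constants that depend only on $n$. It follows that stable band-limited interpolation is equivalent, up to a constant factor in the bandwidth, to the solvability of polynomial interpolation on all small perturbations of the nodes. We apply this to the problem of Golinskii, Malamud and Oridoroga on uniform positivity of the Schoenberg matrices $\|f(|x-y|)\|_{x,y\in X}$. We solve it, up to a dimensional constant, for every radial function $f$ that is positive definite on $\R^{n+1}$.
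\end{abstract}

\textbf{Key words}. Schoenberg matrices, Riesz sequences, Paley--Wiener spaces, interpolation, algebraic curves, polynomial method

\tableofcontents

\section{Introduction}

Matrices whose entries depend only on the distances between points go back to Schoenberg's work on metric embeddings \cite{Sch}. They occur as covariance matrices of isotropic random fields, as interpolation matrices for radial basis functions, and as Gram matrices of translates. In each of these roles one needs to know whether they remain uniformly invertible as the number of points grows.

We write $(u,v)$ and $|u|$ for the inner product and the norm of $\R^n$. The open ball with center $a$ and radius $R$ is $B(a,R)$, and $B_R=B(0,R)$. A set $X$ is \emph{$d$-separated} if its points are at mutual distances at least $d$, and \emph{separated} if this holds for some $d>0$.

\begin{definition}
The class $\Phi_n$ of \emph{radial positive definite functions} consists of the continuous $f:[0,\infty)\to\R$, normalized by $f(0)=1$, for which the \emph{Schoenberg matrix} $\kS_Y(f)=\|f(|x-y|)\|_{x,y\in Y}$ is nonnegative for every finite $Y\subset\R^n$. Such a function is \emph{strongly $X$-positive definite} if there is $\varepsilon>0$ with $\kS_Y(f)\ge\varepsilon I$ for all finite $Y\subset X$.
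\end{definition}

Golinskii, Malamud and Oridoroga \cite{GMO} raised the following question.

\smallskip
\noindent\textbf{Problem I.} \emph{Given $f\in\Phi_n$, for which sets $X\subset\R^n$ is $f$ strongly $X$-positive definite?}
\smallskip

Two-point subsets show that $X$ has to be separated. By Bochner's theorem $f(|x|)=\int e^{i(\xi,x)}\mu_f(d\xi)$ with a probability measure $\mu_f$. So the question is whether the inequality
\begin{equation}\label{RF}
\int\Bigl|\sum_{x\in X}b_xe^{i(\xi,x)}\Bigr|^2\mu(d\xi)\ge\varepsilon\sum_{x\in X}|b_x|^2
\end{equation}
holds for $\mu=\mu_f$ and all finite sums. When \eqref{RF} holds, $\kE_X=\{e^{i(\cdot,x)}\}_{x\in X}$ is called a \emph{Riesz--Fischer sequence} in $L^2(\mu)$. If $\mu$ is the Lebesgue measure on a ball, the opposite inequality is automatic for separated $X$. Then \eqref{RF} says that $\kE_X$ is a Riesz sequence, or equivalently that $X$ is a set of interpolation for the Paley--Wiener space of the ball. Thus Problem~I contains the classical interpolation problem for band-limited functions of several variables.

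\begin{definition}
The \emph{interpolation radius} $\rho(X)$ of a separated set $X$ is the infimum of those $r>0$ for which $\kE_X$ is a Riesz sequence in $L^2(B_r)$.
\end{definition}

Let $D^+(X)$ be the upper uniform density of $X$. For $n=1$ the theorem of Beurling and Kahane \cite{Beu,Kah} states that $\rho(X)=\pi D^+(X)$. For a $d$-separated set in any dimension one has
\[
c\,D^+(X)^{1/n}\le\rho(X)\le C/d ,
\]
by Landau \cite{Lan} on the left and by Ingham and Kahane \cite{Ing,Kah} on the right. Neither bound can be reversed when $n\ge2$. The set $\Z\times\{0\}$ has density zero and $\rho=\pi$, while a finite set has $\rho=0$ whatever its separation. See \cite{OU} for an account of the problem.

\emph{The main goal of this paper is to find a geometric quantity that bounds $\rho(X)$ from both sides for every separated set.} By a \emph{curve} we mean an algebraic set $\Gamma\subset\C^n$ of pure dimension one. It may be reducible, and $\deg\Gamma$ is the sum of the degrees of its components. Distances will be measured to the real points of $\Gamma$.

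\begin{definition}\label{defD}
Let $X\subset\R^n$ be separated, and put
\[
A(X;R,\eta)=\sup_{a,\,\Gamma}\frac{\#\{x\in X\cap B(a,R):\ \dist(x,\Gamma\cap\R^n)<\eta\}}{R\,\deg\Gamma},
\]
where $a\in\R^n$ and $\Gamma$ runs over all curves. The \emph{algebraic density} of $X$ is
\[
\Da(X)=\lim_{\eta\to0}\ \limsup_{R\to\infty}A(X;R,\eta).
\]
The \emph{polynomial density} $\Dp(X)$ is the infimum of those $\sigma>0$ for which there are $\eta,R_0>0$ with the following property. Whenever $R\ge R_0$, $a\in\R^n$, and each $x\in X\cap B(a,R)$ is moved to a point $x'\in B(x,\eta)$, the polynomials of degree at most $\sigma R$ take arbitrary values at the points $x'$.
\end{definition}

The main result is an $n$-dimensional Beurling--Kahane theorem.

\begin{theorem}\label{main}
There is a constant $C_n$, depending only on $n$, such that every separated set $X\subset\R^n$ satisfies
\[
\Da(X)\le\Dp(X)\le\rho(X)\le C_n\Da(X).
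\]
\end{theorem}

The first two inequalities are simple. The third says that algebraic curves are the only obstruction to interpolation. If $\kE_X$ is not a Riesz sequence in $L^2(B_r)$, then for each $\eta>0$ there are arbitrarily large balls $B(a,R)$ and curves $\Gamma$ that pass within $\eta$ of at least $rR\deg\Gamma/(2C_n)$ points of $X\cap B(a,R)$. Note that $C_n$ does not depend on the separation of $X$, and that no norm of the interpolating polynomial enters the definition of $\Dp$. Densities along affine subspaces cannot replace $\Da$, see Example~\ref{ovals}.

Our \emph{second goal is to apply this to Problem I}. For $f\in\Phi_n$ put
\[
r(f)=\sup\{|\xi|:\ \xi\in\operatorname{supp}\mu_f\}\in[0,\infty].
\]

\begin{theorem}\label{schoen}
Let $f\in\Phi_n$ and let $X\subset\R^n$ be separated.
\begin{itemize}
\item[\rm(i)] If $f$ is strongly $X$-positive definite, then $\Da(X)\le r(f)$.
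\item[\rm(ii)] If $f\in\Phi_{n+1}$ and $\Da(X)<r(f)/C_n$, then $f$ is strongly $X$-positive definite.
\item[\rm(iii)] The same conclusion holds if $\mu_f$ dominates a positive multiple of the Lebesgue measure on some ball of radius $r$, and $\Da(X)<r/C_n$. Such a ball exists whenever $f(|\cdot|)\in L^1(\R^n)$.
\end{itemize}
\end{theorem}

Parts (i) and (ii) settle Problem~I for the whole class $\Phi_{n+1}$, up to the factor $C_n$ and with no assumption on the decay of $f$. We do not find the best value of $C_n$. For the rest of $\Phi_n$ the answer is partial, and Example~\ref{zeros} shows that there it is not governed by $r(f)$.

\begin{corollary}\label{transl}
Let $g\in L^2(\R^n)$. Suppose that $\widehat g$ is bounded, vanishes outside a ball of radius $r_2$, and is bounded away from zero on a ball of radius $r_1$. Let $X$ be separated. For $\{g(\cdot-x)\}_{x\in X}$ to be a Riesz sequence in $L^2(\R^n)$ it is necessary that $\Da(X)\le r_2$ and sufficient that $\Da(X)<r_1/C_n$.
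\end{corollary}

The proof of Theorem~\ref{main} goes by induction on $n$. Failure of interpolation produces a measure with a spectral gap on a weak limit of translates of $X$ (Section~\ref{prel}). If such measures can be arbitrarily sparse, one of them lives on a hyperplane (Section~\ref{sparse}). Otherwise there is a stationary random set that carries such measures. We pass to a subset on which the band-limited functions vanishing on it behave in the same way at all points, estimate the Hilbert function of that subset, and obtain the curve as a complete intersection (Section~\ref{stat}). Section~\ref{final} combines these steps.

Several earlier ideas are used. Weak limits are due to Beurling \cite{Beu}, and the treatment of a union by multiplying interpolating functions is due to Kahane \cite{Kah}. The use of $\bar\partial$-estimates for interpolation and for localizing reproducing kernels follows \cite{BO,Lin}. Induction on the dimension was proposed for Fock spaces in \cite{OSV}. The ratio in Definition~\ref{defD} is modeled on Demailly's Seshadri constants \cite{Dem1}, which Luef and Wang \cite{LW} applied to interpolation on lattices in Fock space. Jacobians of vanishing functions appear in the analytic interpolation criterion of Berenstein and Li \cite{BL}. Section~\ref{stat} is an analytic counterpart of the estimates for Hilbert functions and partial degrees of varieties in \cite{CP,Wal}. For exact dependence among finitely many points, theorems of Cayley--Bacharach type place the points on special varieties, see \cite{Ban,LU}. We do not know of an earlier two-sided geometric estimate of $\rho(X)$ for arbitrary separated sets in dimension $n\ge2$.

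\section{Preliminaries}\label{prel}

The letters $c,C$ denote positive constants that depend only on $n$. Balls in $\C^n$ are written $\BB(a,R)$. The quantities $\rho$, $\Da$ and $\Dp$ behave in the same way under dilations, so in the proof of Theorem~\ref{main} \emph{we assume that $X$ is $2$-separated}.

\subsection{Band-limited functions and classical estimates}

The spectrum of a function is the support of its Fourier transform. Let $\kB_s$ be the space of bounded functions whose spectrum is a compact subset of $B_s$, and let $\kT_s$ consist of the Schwartz functions in $\kB_s$. Let $PW_s$ be the Hilbert space of $L^2$-functions with spectrum in $\overline{B_s}$. It embeds continuously in $L^\infty$. A bounded function with spectrum in $\overline{B_s}$ is entire and satisfies
\begin{equation}\label{type}
|F(z)|\le\|F\|_\infty e^{s|\im z|}.
\end{equation}
Conversely, an entire function that is $O(e^{s|\im z|})$ has spectrum in $\overline{B_s}$. Derivatives preserve $\kB_s$, and $\kB_s\kB_t\subset\kB_{s+t}$, $\kB_s\kT_t\subset\kT_{s+t}$. If $F$ obeys \eqref{type} and $P$ is its Taylor polynomial at $0$ of degree $\lceil 8sR\rceil$, then Cauchy's estimates on $\BB(0,4R)$ give
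\begin{equation}\label{taylor}
|F-P|\le\|F\|_\infty e^{-sR}\qquad\text{on }\BB(0,2R).
\end{equation}

We write $\mathcal L_\psi(z;w)=\sum\psi_{z_j\bar z_k}(z)w_j\bar w_k$ for the Levi form, and abbreviate plurisubharmonic to psh. The following known results will be needed.
\begin{itemize}
\item[(F1)] (Ingham, Kahane; see \cite[Section 5]{OU}.) If $S$ is $d$-separated, then for each $y\in S$ some $F\in PW_{C/d}$ equals $1$ at $y$ and $0$ on the rest of $S$, and $\|F\|_2$ is bounded in terms of $n$ and $d$.
\item[(F2)] (Brudnyi and Ganzburg \cite{BG}.) If $P$ is a real polynomial of degree at most $m$ and $E$ is a subset of positive measure of a ball $B\subset\R^n$, then $\sup_B|P|\le(4n|B|/|E|)^m\sup_E|P|$.
\item[(F3)] (Lelong; see \cite[Chapter III]{Dem2}.) If an entire function $H\not\equiv0$ vanishes at $b$, then the measure $\Delta\log|H|$ gives mass at least $c$ to $\BB(b,1)$.
\item[(F4)] (H\"ormander; see \cite[Chapter VIII]{Dem2}.) Let $\psi$ be psh on $\C^n$ with $\mathcal L_\psi(z;w)\ge\lambda(z)|w|^2$ in the sense of distributions, where $\lambda$ is positive and continuous. If $\alpha$ is a smooth $\bar\partial$-closed $(0,1)$-form, then $\bar\partial g=\alpha$ has a solution with $\int|g|^2e^{-2\psi}\le C\int|\alpha|^2\lambda^{-1}e^{-2\psi}$, provided the last integral is finite.
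\item[(F5)] (B\'ezout's inequality; see \cite[Section 2]{Wal}.) If $V\subset\C^n$ is an irreducible variety and $P_1,\dots,P_k$ are nonconstant polynomials, then the degrees of the irreducible components of $V\cap\{P_1=\dots=P_k=0\}$ add up to at most $\deg V\prod\deg P_i$.
\end{itemize}

\subsection{Weak limits and relations}

A sequence of $2$-separated sets $S_k$ \emph{converges weakly} to $S$ if, for all $R,\varepsilon>0$ and all large $k$, each point of $S\cap B_R$ is within $\varepsilon$ of $S_k$ and each point of $S_k\cap B_R$ is within $\varepsilon$ of $S$. The $2$-separated sets, including the empty one, form a compact metrizable space. Let $W(X)$ be the family of all \emph{subsets} of weak limits of translates of $X$. It is compact and translation invariant. The conditions in Definition~\ref{defD} are open, so
\begin{equation}\label{mono}
A(S;R,\eta)\le A(X;R,\eta),\qquad S\in W(X).
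\end{equation}

\begin{definition}
Let $t>0$. A \emph{$t$-relation} on $S$ is a bounded function $\beta:S\to\C$ such that $\sum_{x\in S}\beta(x)F(x)=0$ for all $F\in\kT_t$. A point $y\in S$ is \emph{$t$-dependent} if $\beta(y)\ne0$ for some $t$-relation $\beta$ on $S$.
\end{definition}

In other words, the measure $\sum\beta(x)\delta_x$ has the spectral gap $B_t$. Three properties are immediate.
\begin{itemize}
\item A nonzero relation is not supported at a single point.
\item If $G\in\kB_s$ with $s<t$, then $G\beta$ is a $(t-s)$-relation.
\item If $S_k\to S$ and $\beta_k$ are $t$-relations on $S_k$ with $|\beta_k|\le1=\beta_k(0)$, then a subsequence converges to a $t$-relation $\beta$ on $S$ with $\beta(0)=1$.
\end{itemize}

Let $e_y$ be the indicator of $\{y\}$. Given $t$, fix a sequence $(F_k)$ that is dense in $\kT_t$ for the Schwartz topology, and put
\[
E_k(S,y)=\sum_{x\in S}|F_k(x-y)-e_y(x)|,\qquad y\in S.
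\]
This is a continuous function of the pair $(S,y)$. By the Hahn--Banach theorem in $\ell^1(S)$, the point $y$ is $t$-dependent if and only if $\inf_kE_k(S,y)>0$. We call $y$ \emph{$M$-good} (at level $t$) if $E_k(S,y)<1/2$ for some $k\le M$. This is an open condition. A point that is $M$-good for no $M$ is $t$-dependent.

\begin{lemma}\label{good}
Let $G$ be the set of $M$-good points of $S$. There are uniformly bounded functions $L_y\in\kB_t$, $y\in G$, with $L_y=e_y$ on $G$.
\end{lemma}

\begin{proof}
For $x\in G$ choose $k(x)\le M$ with $E_{k(x)}(S,x)<1/2$. The operator $T$ on $\ell^1(G)$ defined by $Te_x=F_{k(x)}(\cdot-x)|_G$ satisfies $\|T-I\|\le1/2$. Put $b=T^{-1}e_y$ and $L_y=\sum_xb(x)F_{k(x)}(\cdot-x)$. Here $\|b\|_1\le2$.
\end{proof}

\begin{proposition}\label{crit}
{\rm(i)} If $0<t<\rho(X)$, then some $S\in W(X)$ carries a nonzero $t$-relation.

{\rm(ii)} Let \eqref{RF} hold for a finite measure $\mu$ supported in $\{|\xi|\le r\}$, and let $t>r$. Then for all $S\in W(X)$ and $y\in S$ there is $L_y\in\kT_t$ with $L_y=e_y$ on $S$ and
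\begin{equation}\label{decay}
|L_y(x)|+|\nabla L_y(x)|\le M(1+|x-y|)^{-n-1},
\end{equation}
where $M$ is independent of $S$ and $y$. In particular no $S\in W(X)$ carries a nonzero $t$-relation, and $\rho(X)\le r$.
\end{proposition}

\begin{proof}
Take a small $\epsilon>0$ and $\phi\in\kT_\epsilon$ with $\phi(0)=1$.

(i). Suppose that there is no such relation. By the compactness of $\{S\in W(X):0\in S\}$, there is an $M$ for which every point of $X$ is $M$-good. Given a finite sequence $(b_y)$, use Lemma~\ref{good} to form $F=\sum\bar b_yL_y\phi(\cdot-y)$. Then $F\in PW_{t+\epsilon}$, $\|F\|_2=O(\|b\|_2)$ and $\sum b_yF(y)=\|b\|_2^2$. Fourier inversion and the Cauchy--Schwarz inequality give \eqref{RF} on $B_{t+\epsilon}$. Hence $\rho(X)\le t$, a contradiction.

(ii). Inequality \eqref{RF} involves finite sums only, so it passes to every $S\in W(X)$ with the same constant. Hence there are functions $g_y$, of uniformly bounded norm in $L^2(\mu)$, such that $G_y(x)=\int e^{i(\xi,x)}g_y(\xi)\mu(d\xi)$ equals $e_y$ on $S$. Put $L_y=G_y\phi(\cdot-y)$. Testing a $t$-relation against $L_y$ shows that it vanishes at $y$. The bound $\rho(X)\le r$ now follows from (i).
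\end{proof}

\subsection{The necessary condition}

\begin{proposition}\label{nec}
$\Da(X)\le\Dp(X)\le\rho(X)<\infty$.
\end{proposition}

\begin{proof}
By (F5), a polynomial of degree at most $m$ with more than $md$ zeros on an irreducible curve of degree $d$ vanishes on that curve. So the restrictions of such polynomials to any curve $\Gamma$ span a space of dimension at most $(m+1)\deg\Gamma$. Let $\sigma,\eta,R_0$ be as in the definition of $\Dp$. Moving the points that are within $\eta$ of $\Gamma\cap\R^n$ onto $\Gamma$, we get $A(X;R,\eta)\le\sigma+1/R$ for $R\ge R_0$. This proves the first inequality.

The radius $\rho(X)$ is finite by the Ingham--Kahane bound. Let $\sigma>r>\rho(X)$, and take $L_y\in\kT_r$, $y\in X$, from Proposition~\ref{crit}(ii). By \eqref{decay} there is $\eta\in(0,1)$ such that, for all $a$ and $R$ and all $x'\in B(x,\eta)$, the matrix $\|L_y(x')\|_{x,y\in X\cap B(a,R)}$ differs from $I$ by at most $1/2$ in the row-sum norm.

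Put $\lambda=r(R+1)$ and $m=\lfloor\sigma R\rfloor$, and fix $\kappa>0$ with $r\sinh\kappa<\sigma\kappa$. The function $e^{i\lambda u}$ is bounded by $e^{\lambda\sinh\kappa}$ in the ellipse with foci $\pm1$ and minor semi-axis $\sinh\kappa$. So on $[-1,1]$ it is within $O(e^{\lambda\sinh\kappa-m\kappa})$ of its Chebyshev sum of degree $m$. Substitute $u=(\xi,x-a)/\lambda$ in the Fourier integral of $L_y$. This approximates $L_y$ on $B(a,R+1)$ by a polynomial of degree at most $m$, with an error exponentially small in $R$. The matrix has $O(R^n)$ columns, so for large $R$ it stays invertible when the $L_y$ are replaced by these polynomials. Hence $\Dp(X)\le\sigma$.
\end{proof}

\section{Sparse sets from the complex analysis viewpoint}\label{sparse}

Put $\underline d(S)=\liminf_{R\to\infty}R^{-n}\#(S\cap B_R)$. This number does not change when $S$ is translated or when a point is added to it. In this section we show that relations on sets with small $\underline d$ can be compressed onto a hyperplane.

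\subsection{Two lemmas on plurisubharmonic weights}

\begin{lemma}\label{weight}
Let $R\ge1$, $0<\delta\le1$, and let $Y\subset B_R$ be $2$-separated with $\#Y\le\delta R^n$. There is a continuous psh function $v\ge0$ on $\C^n$ such that $v\le C\delta^{1/(2n)}R$ on $\BB(0,2R)$, and $\Delta v$ has mass at least $1$ in each ball $\BB(y,2)$, $y\in Y$.
\end{lemma}

\begin{proof}
Let $N=\#Y\ge1$ and $m=\lceil nN^{1/n}\rceil$. By counting dimensions, some real polynomial $P$ of degree at most $m$ vanishes on $Y$ and has $\sup_{B_{2R}}|P|=1$. Bernstein's growth estimate, applied in each variable on an inscribed cube, gives $|P|\le C^m$ on $\BB(0,2R)$.

Put $\gamma=(cN/R^n)^m$. If $c$ is small, (F2) shows that $\{x\in B_{2R}:|P(x)|\le\gamma\}$ has measure at most $N|B_1|/2$. The balls $B(y,1)$ are disjoint, so on at least half of them $|P|$ exceeds $\gamma$ somewhere. On such a ball $P$ takes all values in $[0,\gamma]$ or all values in $[-\gamma,0]$. Define
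\[
v_1=1+\frac12\int_{-1}^1\log|P/\gamma-\theta|\,d\theta .
\]
This function is continuous, psh and nonnegative. By (F3), $\Delta v_1$ has mass at least $c$ in $\BB(y,2)$ for at least half of the points $y\in Y$. On $\BB(0,2R)$ we have
\[
v_1\le Cm\log(CR^n/N)\le CR\,(N/R^n)^{1/(2n)}.
\]
Repeat the construction for the remaining points until none is left. The number $N$ is at least halved at each step, so the upper bounds are dominated by a geometric series. Take $v=C\sum_kv_k$.
\end{proof}

For a weight $\varphi$ we write $\|F\|_E^2=\int_E|F|^2e^{-2\varphi}$ and $\|F\|=\|F\|_{\C^n}$.

\begin{lemma}\label{cut}
Let $\varphi$ be smooth and strictly psh on $\C^n$, let $|\cdot|_*$ be a Hermitian norm, and let $E=\{z:|z-b|_*<1\}$. Suppose that $\mathcal L_\varphi(z;w)\ge Q|w|_*^2$ on $E$, where $Q$ is large in terms of $n$. Then for every entire $F$ there is an entire $G$ with
\[
G(b)=F(b),\qquad\|G\|\le(1+CQ^{-1/2})\|F\|_E .
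\]
\end{lemma}

\begin{proof}
After an affine change of variables $b=0$ and $E=\BB(0,1)$. Fix a smooth function $0\le\theta\le1$, compactly supported in $E$ and equal to $1$ on $\BB(0,1/2)$. Put $\psi=\varphi+n\theta\log|z|\le\varphi$. The Levi form of the added term is at least $-C|w|^2$ on $E$ and vanishes elsewhere. So (F4) applies, with $\lambda$ equal to half the least eigenvalue of $\mathcal L_\varphi$. It gives $g$ with $\bar\partial g=F\bar\partial\theta$ and
\[
\|g\|^2\le\int|g|^2e^{-2\psi}\le CQ^{-1}\|F\|_E^2 .
\]
Near $0$ the function $g$ is holomorphic and $e^{-2\psi}$ is not integrable, so $g(0)=0$. Take $G=\theta F-g$.
\end{proof}

\subsection{Compression onto a hyperplane}

\begin{proposition}\label{descent}
Let $0<t'<t$. Suppose that no set in $W(X)$ that lies in a hyperplane carries a nonzero $t'$-relation. Then there is $\delta>0$ such that $\underline d(S)\ge\delta$ for every $S\in W(X)$ that carries a nonzero $t$-relation.
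\end{proposition}

\begin{proof}
We prove the following claim. For every large $Q$ there is $\delta(Q)>0$ with this property. If $S$ carries a nonzero $t$-relation and $\underline d(S)<\delta(Q)$, then there are $a\in S$, a complex linear form $\ell$ of norm one, and a $t'$-relation $\beta'$ on $S$ with $|\beta'|\le1=\beta'(a)$ and
\begin{equation}\label{claim}
|\beta'(x)|\le CQ^{-1/4}\quad\text{whenever }|x-a|<Q^2,\ \ |\ell(x-a)|\ge2/Q .
\end{equation}
If the proposition were false, such a set $S$ would exist for each $Q$. Translate $a$ to $0$ and let $Q\to\infty$ along a subsequence. The limit is a nonzero $t'$-relation supported in $\{x\in\R^n:\ell(x)=0\}$ for some $\ell\ne0$. This set lies in a hyperplane, contrary to the hypothesis.

\smallskip
\emph{1. The weight.} Put $\kappa=(t-t')/3$ and $L=Q^2$, and assume $Q\ge45/\kappa$. Choose a smooth $\chi\ge0$ supported in $\BB(0,4L)$ and equal to $4nQ^3$ on $\BB(0,3L)$. Put $K=\int\chi$ and $\omega=\kappa/(32K)$. Choose $\delta=\delta(Q)$ so that the upper bound in Lemma~\ref{weight} is at most $\omega R$.

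Let $\beta$ be a nonzero $t$-relation on $S$ and let $\underline d(S)<\delta$. We may assume that $0\in S$, $|\beta|\le1$ and $|\beta(0)|\ge1/2$. There are arbitrarily large $R$ for which $Y=S\cap B_R$ has at most $\delta R^n$ points. For such an $R$ take $v$ from Lemma~\ref{weight}, and consider the pluriharmonic function
\[
q(z)=\omega R\bigl(9-8R^{-2}\operatorname{Re}(z_1^2+\dots+z_n^2)\bigr).
\]
Since $\operatorname{Re}\sum z_j^2=|z|^2-2|\im z|^2$, on $\BB(0,2R)$ we have
\begin{equation}\label{vq}
\omega R\Bigl(9-\frac{8|z|^2}{R^2}\Bigr)\le v+q\le\omega R\Bigl(10-\frac{8|z|^2}{R^2}\Bigr)+32\omega|\im z| .
\end{equation}
Let $u=\max(v+q,\,32\omega|\im z|)$ on $\BB(0,2R)$ and $u=32\omega|\im z|$ elsewhere. The two definitions agree for $3R/2\le|z|<2R$, so $u$ is psh on $\C^n$. If $R$ is large, then $u=v+q$ on each ball $\BB(y,2)$, $y\in Y$. The weight
\[
\varphi=u*\chi+\kappa\sqrt{L^2+|\im z|^2}
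\]
is smooth and strictly psh. For large $R$, \eqref{vq} gives
\begin{equation}\label{phi}
\begin{aligned}
\varphi&\le10K\omega R+2\kappa|\im z|+O(1)&&\text{on }\C^n,\\
\varphi&\ge8K\omega R&&\text{on }\BB(0,L),\\
\varphi&\le3K\omega R+O(1)&&\text{on }\BB(x,1)\ \text{ for }x\in\R^n\setminus B_R,
\end{aligned}
\end{equation}
where $O(1)$ does not depend on $R$.

\smallskip
\emph{2. Its curvature.} Let $a\in Y$. The integral of $\mathcal L_u$ over $\BB(a,2)$ is a nonnegative Hermitian form of trace at least $1/4$. So it dominates $|\ell(w)|^2/(4n)$ for some linear form $\ell=\ell_a$ of norm one. The Levi form of the second term of $\varphi$ is at least $\kappa|w|^2/(45L)$ for $|\im z|\le2L$. Therefore
\[
\mathcal L_\varphi(z;w)\ge Q|w|_*^2\ \text{ on }\BB(a,2L),\qquad|w|_*^2:=Q^2|\ell(w)|^2+L^{-2}|w|^2 .
\]
Thus Lemma~\ref{cut} applies to $E_x=\{z:|z-x|_*<1\}$ for every $x\in B(a,L)$.

\smallskip
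\emph{3. The multiplier.} Let $\kH$ be the Hilbert space of entire functions with $\|F\|<\infty$, and let $\Lambda(z)$ be the norm of evaluation at $z$. The mean value inequality gives $\Lambda(z)\le C\sup_{\BB(z,1)}e^\varphi$. By \eqref{phi} it follows that $\kH\subset\kB_{3\kappa}$, and that $\Lambda(x)\le e^{3K\omega R+O(1)}$ for real $|x|\ge R$. Lemma~\ref{cut} with $b=a=0$ and $F=1$ gives $\Lambda(0)\ge e^{8K\omega R-O(1)}$. Fix $R$ so large that $\Lambda(x)<\Lambda(0)/2$ for real $|x|\ge R$. Then $|\beta|\Lambda$ attains its maximum over $S$ at some point $a\in Y$. From now on $\ell$ and $E_x$ refer to this point.

For $x\in B(a,L)$ we have $\Lambda(x)>0$ by Lemma~\ref{cut}. Let $k_x$ be the reproducing kernel at $x$, normalized by $\|k_x\|=1$ and $k_x(x)=\Lambda(x)$. Every $G\in\kH$ with $G(x)=k_x(x)$ has norm at least $1$. So Lemma~\ref{cut} gives $\|k_x\|_{E_x}\ge(1+CQ^{-1/2})^{-1}$, and the norm of $k_x$ outside $E_x$ is at most $CQ^{-1/4}$. If $|\ell(x-a)|\ge2/Q$, then $E_a$ and $E_x$ are disjoint, and hence
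\[
|k_a(x)|=\Lambda(x)\,|\langle k_a,k_x\rangle|\le CQ^{-1/4}\Lambda(x).
\]
Also $|k_a|\le\Lambda$ everywhere. Since $k_a\in\kB_{3\kappa}$, the function $\beta'=k_a\beta/(\Lambda(a)\beta(a))$ is a $t'$-relation. By the choice of $a$ it satisfies $|\beta'|\le1=\beta'(a)$ and \eqref{claim}.
\end{proof}

\section{Stationary sets and the polynomial method}\label{stat}

In this section $n\ge2$. A \emph{stationary set} is a random element $S$ of $W(X)$ that is almost surely nonempty and has a translation invariant law. Its intensity $D(S)$ is defined by $\EE\,\#(S\cap B_R)=D(S)R^n$. A subset of $S$ selected by a Borel rule that commutes with translations has an intensity in the same sense. If such subsets decrease almost surely to the empty set, their intensities tend to zero.

\subsection{Hilbert function and ranks}

A finite sequence in a Hilbert space is \emph{$\gamma$-triangular} if each term is at distance at least $\gamma$ from the span of the preceding terms. Subsequences inherit this property. For functionals $\lambda_1,\dots,\lambda_N$ it means that there are vectors $U_k$ with
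\begin{equation}\label{tri}
\|U_k\|\le1/\gamma,\qquad\lambda_k(U_k)=1,\qquad\lambda_l(U_k)=0\quad(l<k).
\end{equation}

\begin{lemma}\label{vol}
Let $v_1,\dots,v_N$ be $\gamma$-triangular with $\|v_k\|\le B$. If each $v_k$ is within $\epsilon<\gamma^2/(4B)$ of a finite-dimensional subspace $V$, then $\dim V\ge N/2$.
\end{lemma}

\begin{proof}
Write $v_k=p_k+q_k$ with $p_k\in V$ and $q_k\perp V$, and expand $v_1\wedge\dots\wedge v_N$. If $\dim V<N/2$, every nonzero term has more than $N/2$ factors $q_k$. Since $\epsilon<B$, this gives $\gamma^N\le2^N(B\epsilon)^{N/2}<\gamma^N$, which is absurd.
\end{proof}

For a finite set $Y$ let $N_s(Y,\gamma)$ be the greatest length of a $\gamma$-triangular sequence of evaluation functionals $\delta_y$, $y\in Y$, on $PW_s$. The \emph{Hilbert function} of a stationary set $S$ is
\[
h(s)=\sup_{\gamma>0}\ \liminf_{R\to\infty}R^{-n}\,\EE N_s(S\cap B_R,\gamma).
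\]
It is nondecreasing, and
\begin{equation}\label{hbasic}
h(s)=D(S)\ \text{ for }s\ge C,\qquad h(s)\ge cs^n\ \text{ for all small }s>0 .
\end{equation}
The first statement follows from (F1). For the second put $d=C/s$. If $s$ is small enough, depending on the law of $S$, then a ball of radius $d$ meets $S$ with probability at least $1/2$. For large $R$ the ball $B_R$ contains $c(R/d)^n$ such balls at mutual distances at least $d$. Pick a point of $S$ in each ball that meets $S$, and apply (F1).

Next put
\[
I_s(S)=\{F\in\kB_s:\ F|_S=0\},\qquad\rk_s(y)=\dim\{\nabla F(y):F\in I_s(S)\},\quad y\in S .
\]
The space $I_s(S)$ is closed under conjugation. So $\rk_s(y)\ge i$ if and only if the following holds for all large $M$:
\begin{equation}\label{star}
\parbox{0.8\textwidth}{there are $i$ real functions that vanish on $S$, are bounded by $M$, have spectrum in $\overline{B_{s-1/M}}$, and have orthonormal gradients at $y$.}
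\end{equation}
By \eqref{type} and Montel's theorem, \eqref{star} is a closed condition on $(S,y)$. Hence the rank is a Borel function. Define $s_1\le\dots\le s_n$ by
\[
s_i=\inf\{s>0:\ \text{almost surely }\rk_s(y)\ge i\text{ for all }y\in S\}.
\]
These numbers play the part of the degrees of the successive equations of a variety.

\subsection{Growth of the Hilbert function}

As long as the rank equals $i$, the Hilbert function grows at least like that of a variety of codimension $i$.

\begin{lemma}\label{growth}
Let $0\le i<n$ and $0<a\le b$. Suppose that almost surely $\rk_a(y)=\rk_b(y)=i$ for all $y\in S$. Then $h(b)\ge c(b/a)^{n-i}h(a)$.
\end{lemma}

\begin{proof}
Put $m=\lfloor b/((n+3)a)\rfloor$. If $m=0$, the claim follows from monotonicity. Let $m\ge1$, and put
\[
b'=(m+1)a,\qquad p=\binom{m-1+n-i}{n-i}\ge c(b/a)^{n-i}.
\]
We show that $h(b')\ge p\,h(a)/2$. By a jet we mean a Taylor polynomial of degree less than $m$. We use the same Euclidean norm on jets at all points, and regard functionals on jets as functionals on $PW_{b'}$.

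\smallskip
\emph{1. Almost surely, at each $y\in S$ there are $p$ independent functionals on jets that lie in the closed span of $\{\delta_x\}_{x\in S}$.} Choose $F_1,\dots,F_i\in I_a(S)$ with independent gradients at $y$. After renumbering the coordinates, $\partial(F_1,\dots,F_i)/\partial(x_1,\dots,x_i)$ is invertible at $y$. Define the vector fields
\[
T_kG=\det\frac{\partial(F_1,\dots,F_i,G)}{\partial(x_1,\dots,x_i,x_k)},\qquad i<k\le n .
\]
For $i=0$ these are the partial derivatives. They are linearly independent at $y$. If $G\in I_s(S)$ and $s\le b$, then $T_kG\in I_{s+ia}(S)$, because $\rk_b=i$ at every point of $S$.

A function $G\in PW_{b'}$ that vanishes on $S$ belongs to $I_{(m+2)a}(S)$. Since $(m+2)a+(m-1)ia\le b$, it is annihilated by the $p$ functionals
\[
G\mapsto T_{i+1}^{\alpha_{i+1}}\cdots T_n^{\alpha_n}G(y),\qquad|\alpha|<m .
\]
So these functionals lie in the closed span of the $\delta_x$. They depend only on the jet of $G$ at $y$, and they are independent because their principal symbols are.

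\smallskip
\emph{2. Triangular points give triangular jets.} Fix $\gamma>0$. Let $y_1,\dots,y_N\in S\cap B_R$ be a longest $\gamma$-triangular sequence for $PW_a$, and let $U_k\in PW_a$ be as in \eqref{tri}. Fix $\phi\in\kT_a$ with $\phi(0)=1$. Every jet of norm one at $y_k$ is the jet of a function
\[
G(x)=U_k(x)^mP(x-y_k)\phi(x-y_k),\qquad\deg P<m .
\]
We have $U_k(y_k)=1$, and the derivatives of $U_k$ are bounded in terms of $a$ and $\gamma$. Hence $G\in PW_{b'}$ and $\|G\|_2\le1/\gamma_1$, where $\gamma_1>0$ depends only on $a,m,\gamma,n$. The jets of $G$ at $y_1,\dots,y_{k-1}$ vanish.

Therefore, if we choose any $p$ orthonormal functionals on jets at each $y_k$ and list them in the order of $k$, we get a $\gamma_1$-triangular sequence for $PW_{b'}$. Its terms have norm at most some $B=B(a,m,n)$. Fix $0<\epsilon<\gamma_1^2/(8B)$.

\smallskip
\emph{3. Counting.} Call $y\in S$ \emph{$M$-regular} if there are $p$ orthonormal functionals on jets at $y$, each at distance at most $\epsilon$ from a sum
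\[
\sum_{x\in S,\ |x-y|\le M}b_x\delta_x\qquad\text{with }\sum|b_x|\le M .
\]
This is a closed condition on $(S,y)$. By Step 1, the intensity of the set $Z_M$ of irregular points tends to $0$ as $M\to\infty$.

Let $V$ be the span of a longest $(\epsilon/M)$-triangular sequence of evaluations on $PW_{b'}$ at points of $S\cap B_{R+M}$. Each $\delta_x$ with $x\in S\cap B_{R+M}$ is within $\epsilon/M$ of $V$, since otherwise the sequence could be extended. So the functionals attached to the regular points $y_k$ are within $2\epsilon$ of $V$. Lemma~\ref{vol} gives
\[
N_{b'}(S\cap B_{R+M},\epsilon/M)\ge\frac p2\Bigl(N_a(S\cap B_R,\gamma)-\#(Z_M\cap B_R)\Bigr).
\]
Take expectations and divide by $R^n$. Let $R\to\infty$, then $M\to\infty$, and then $\gamma\to0$.
\end{proof}

\subsection{Construction of the curves}

\begin{lemma}\label{curve}
Let $0\le j\le n-1$, let $a_i>s_i$ for $1\le i\le j$, and let $a>0$. Then
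\[
h(a)\le C\,\Da(X)\,a_1\cdots a_j\,a^{n-1-j}.
\]
\end{lemma}

\begin{proof}
In this proof we call $y\in S$ \emph{$M$-regular} if \eqref{star} holds with $s=a_i$ for each $i\le j$. The intensity of the irregular points tends to $0$ as $M\to\infty$. Fix $\gamma$, $M$ and $\eta$. Let $y_1,\dots,y_N\in S\cap B_R$, $N\ge1$, be regular points that form a $\gamma$-triangular sequence for $PW_a$. We show that for all large $R$, uniformly in $S$ and in the sequence, there is a curve $\Gamma$ with
\begin{equation}\label{deg}
\deg\Gamma\le Ca_1\cdots a_ja^{n-1-j}R^{n-1}
\end{equation}
whose real points come within $\eta$ of at least $N/2$ of the $y_k$. Then \eqref{mono} gives
\[
N\le C\,A(X;R,\eta)\,a_1\cdots a_ja^{n-1-j}R^n .
\]
So $N_a(S\cap B_R,\gamma)$ is at most this bound plus the number of irregular points in $B_R$. The lemma follows on taking expectations and letting $R\to\infty$, and then $M\to\infty$, $\eta\to0$ and $\gamma\to0$. Note that $N\le CR^n$.

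\smallskip
\emph{1. Band-limited equations.} We construct real functions $F_i\in I_{a_i}(S)$, $i\le j$, such that $\|F_i\|_\infty\le nMN$ and the sequence $\nabla F_1(y_k),\dots,\nabla F_j(y_k)$ is $(4N)^{-1}$-triangular for every $k$. Suppose that $F_1,\dots,F_{i-1}$ have been chosen. By \eqref{star}, for each $k$ there is a real $G_k\in I_{a_i}(S)$ with $\|G_k\|_\infty\le nM$ whose gradient at $y_k$ is a unit vector $w_k$ orthogonal to all $\nabla F_l(y_k)$, $l<i$. Put $F_i=\sum_k\theta_kG_k$, where the $\theta_k$ are independent and uniform on $[0,1]$.

The number $(\nabla F_i(y_k),w_k)$ equals $\theta_k$ plus a term that does not involve $\theta_k$. So its modulus is less than $(4N)^{-1}$ with probability at most $(2N)^{-1}$. Some choice of the $\theta_k$ therefore works for all $k$.

\smallskip
\emph{2. Polynomial equations.} Let $P_i$ be the Taylor polynomial of $F_i$ of degree $\lceil8a_iR\rceil$, and let $P=(P_1,\dots,P_j)$. By \eqref{taylor} and Cauchy's estimates, $P_i-F_i$ and its first two derivatives are exponentially small in $R$ on $B_{R+1}$. Thus $P(y_k)$ is exponentially small. The differential $dP(y_k)$ has a right inverse whose norm is bounded by a fixed power of $R$. The second derivatives of $P$ are $O(R^n)$ on $B_{R+1}$.

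For large $R$, Newton's iteration from $y_k$ therefore converges to a real point $y_k'$, exponentially close to $y_k$, at which $P$ vanishes and $\nabla P_1,\dots,\nabla P_j$ are independent. If $j=0$, we put $y'_k=y_k$.

\smallskip
\emph{3. The remaining equations.} Let $m=\lceil8aR\rceil$. For $F\in PW_a$ let $\lambda_k(F)$ be the value at $y_k'$ of the Taylor polynomial of $F$ of degree $m$. By \eqref{taylor}, $\|\lambda_k-\delta_{y_k}\|\to0$ uniformly as $R\to\infty$. By Lemma~\ref{vol}, the $\lambda_k$ span a space of dimension at least $N/2$. Hence there is a set $Z$ of at least $N/2$ of the points $y'_k$ on which the polynomials of degree at most $m$ take arbitrary values.

For $z\in Z$ let $\Pi_z$ be such a polynomial with $\Pi_z=e_z$ on $Z$. For any vector $w$, the polynomial $\Pi_z(x)\,(w,x-z)$ vanishes on $Z$ and has gradient $w$ at $z$. So a generic choice of polynomials $P_{j+1},\dots,P_{n-1}$ of degree at most $m+1$ vanishing on $Z$ makes $\nabla P_1,\dots,\nabla P_{n-1}$ independent at every point of $Z$.

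Each $z\in Z$ then lies on a one-dimensional component of $\{P_1=\dots=P_{n-1}=0\}$. Let $\Gamma$ be the union of these components. It satisfies \eqref{deg} by (F5).
\end{proof}

\subsection{Making the ranks constant}

Lemma~\ref{growth} needs the same rank at all points. We arrange this by multiplying relations by Jacobians. Each multiplication narrows the spectral gap, but it lowers one of the numbers $s_i$ by a comparable amount, so the total loss is bounded.

\begin{proposition}\label{stationary}
Let $t_0>0$. Suppose that there is $\delta>0$ such that $\underline d(S)\ge\delta$ for every $S\in W(X)$ carrying a nonzero $(t_0/2)$-relation. Suppose also that some translation invariant probability measure on $W(X)$ gives positive mass to the sets that carry a nonzero $t_0$-relation. Then $t_0\le C'_n\Da(X)$, where $C_n'$ depends only on $n$.
\end{proposition}

\begin{proof}
Put $\sigma=t_0/(4n^2)$. For a stationary set $S$ let $\tau_i=\min(s_i,\sigma)$. Call a pair $(S,t)$ \emph{admissible} if almost surely every point of $S$ is $t$-dependent and
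\begin{equation}\label{adm}
t-n(\tau_1+\dots+\tau_n)\ge3t_0/4 .
\end{equation}
An admissible pair with $t=t_0$ exists. Indeed, take the set of $t_0$-dependent points of the given random set, conditioned on being nonempty. Every $t_0$-relation is supported on this subset.

\smallskip
\emph{1. The numbers $\tau_i$ are bounded below.} Let $(S,t)$ be admissible. Since $t\ge t_0/2$, Fatou's lemma gives $D(S)\ge\delta$. By \eqref{hbasic} and Lemma~\ref{curve} with $j=1$, we have $\delta\le C\Da(X)a_1$ for every $a_1>s_1$. As $\Da(X)<\infty$, there is $\tau_*>0$ such that $\tau_i\ge\tau_1\ge\tau_*$ for all admissible pairs.

\smallskip
\emph{2. Refinement.} Let $(S,t)$ be admissible. Suppose that for some $i$, with $s=\tau_i/2$, the set
\[
S'=\{y\in S:\ \rk_s(y)\ge i\}
\]
is nonempty with positive probability. Conditioned on this event, $S'$ is a stationary set. Let $y\in S'$. Choose $F_1,\dots,F_i\in I_s(S)$ and an $i\times i$ minor $J$ of their Jacobi matrix with $J(y)\ne0$. Then $J\in\kB_{ns}$, and $J$ vanishes on $S\setminus S'$. If $\beta$ is a $t$-relation on $S$ with $\beta(y)\ne0$, then $J\beta$ is a $(t-ns)$-relation on $S'$ that does not vanish at $y$.

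Ranks do not decrease on passing to a subset. So $\tau_l(S')\le\tau_l(S)$ for all $l$, and $\tau_i(S')\le s=\tau_i(S)-s$. Therefore $(S',t-ns)$ is admissible.

Each refinement at least halves one of the $\tau_i$ and increases none. By Step 1 the process stops. We arrive at an admissible pair $(S,t)$ for which almost surely
\begin{equation}\label{unif}
\rk_{\tau_i/2}(y)<i\qquad\text{for all }y\in S,\ \ 1\le i\le n .
\end{equation}

\smallskip
\emph{3. We have $s_n\ge\sigma$.} Otherwise take a typical realization of $S$, a point $y\in S$, and $F_1,\dots,F_n\in I_\sigma(S)$ with independent gradients at $y$. Write
\[
F_l(x)=\sum_kH_{lk}(x)(x_k-y_k),\qquad H_{lk}(x)=\int_0^1\partial_kF_l(y+\theta(x-y))\,d\theta .
\]
By \eqref{type}, $H_{lk}\in\kB_\sigma$. So $H=\det\|H_{lk}\|$ belongs to $\kB_{n\sigma}$. It vanishes on $S\setminus\{y\}$, and $H(y)\ne0$. Since $n\sigma<t$ and $y$ is $t$-dependent, multiplication by $H$ produces a nonzero relation supported at one point. This is impossible.

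\smallskip
\emph{4. Conclusion.} Let $j\le n-1$ be the number of indices $i$ with $s_i<\sigma$. Put $a_i=2\tau_i$ for $1\le i\le j+1$. Then $a_i>s_i$ for $i\le j$, and $a_{j+1}=2\sigma$. By \eqref{hbasic} choose $0<a_0\le a_1$ with $h(a_0)\ge ca_0^n$. For $0\le i\le j$ we have
\[
h(a_{i+1})\ge c\,(a_{i+1}/a_i)^{n-i}\,h(a_i).
\]
If $a_{i+1}<4a_i$, this follows from monotonicity. Otherwise it follows from Lemma~\ref{growth} with $a=a_i$ and $b=a_{i+1}/4$, because $\rk_a\ge i$ by the choice of $a_i$ and $\rk_b\le i$ by \eqref{unif}. Multiplying these inequalities and applying Lemma~\ref{curve}, we obtain
\[
c\,a_1\cdots a_j\,\sigma^{n-j}\le h(2\sigma)\le C\,\Da(X)\,a_1\cdots a_j\,\sigma^{n-1-j}.
\]
Hence $\sigma\le C\Da(X)$, as required.
\end{proof}

\section{Schoenberg matrices and Riesz sequences}\label{final}

\subsection{The interpolation radius}

\begin{theorem}[=Theorem \ref{main}]
Every separated set $X\subset\R^n$ satisfies
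\[
\Da(X)\le\Dp(X)\le\rho(X)\le C_n\Da(X).
\]
\end{theorem}

\begin{proof}
By Proposition~\ref{nec} only the last inequality remains. For $n=1$ the only curve is $\C$, so $\Da(X)=2D^+(X)$, and the Beurling--Kahane theorem gives the claim with $C_1=\pi/2$. Let $n\ge2$, assume the theorem in dimension $n-1$, and fix
\[
t_0>\max(2C_{n-1},C_n')\,\Da(X).
\]
It suffices to prove that $\rho(X)\le3t_0/2$.

Choose $t'$ with $C_{n-1}\Da(X)<t'<t_0/2$. Let $S\in W(X)$ lie in a hyperplane, which we identify with $\R^{n-1}$. By \eqref{mono} and the induction hypothesis, the interpolation radius of $S$ in $\R^{n-1}$ is less than $t'$. Each function in $\kT_{t'}(\R^{n-1})$ extends to a function in $\kT_{t'}(\R^n)$, by multiplication with a function of the last variable that has small spectrum. So a $t'$-relation on $S$ is also a $t'$-relation in $\R^{n-1}$, and it vanishes by Proposition~\ref{crit}(ii).

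Proposition~\ref{descent} now gives $\delta>0$ such that
\begin{equation}\label{dense}
\underline d(S)\ge\delta\quad\text{if $S\in W(X)$ carries a nonzero $(t_0/2)$-relation.}
\end{equation}

Suppose that $\rho(X)>3t_0/2$. By Proposition~\ref{crit}(i), some $S\in W(X)$ carries a nonzero $(3t_0/2)$-relation $\beta$. Let $S_M$ be the set of points of $S$ that are not $M$-good at level $t_0$. We claim that $\underline d(S_M)\ge\delta$ for every $M$. If $\beta$ is supported on $S_M$, this follows from \eqref{dense}. Otherwise $\beta(y)\ne0$ at some $M$-good point $y$. With $L_y$ from Lemma~\ref{good}, the product $L_y\beta$ is a nonzero $(t_0/2)$-relation on $S_M\cup\{y\}$, and \eqref{dense} applies again.

Choose $R_M\ge M$ with $\#(S_M\cap B_{R_M})\ge\delta R_M^n/2$. Let $\PP_M$ be the law of $S-x$, where $x$ is uniformly distributed in $B_{2R_M}$. Let $\PP$ be a weak limit point of the $\PP_M$. It is a translation invariant probability measure on $W(X)$.

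Let $K_M$ be the family of sets in $W(X)$ that have a point in $\overline{B_1}$ which is not $M$-good. The $K_M$ are closed and decreasing. Since the unit balls around the points of $S$ are disjoint,
\[
\PP_{M'}(K_M)\ge\PP_{M'}(K_{M'})\ge2^{-n-1}\delta\qquad(M'\ge M).
\]
Hence $\PP(\bigcap_MK_M)\ge2^{-n-1}\delta$. A set in this intersection has finitely many points in $\overline{B_1}$, so one of them is $M$-good for no $M$. Such a set carries a nonzero $t_0$-relation. Proposition~\ref{stationary} gives $t_0\le C_n'\Da(X)$, contrary to the choice of $t_0$.
\end{proof}

\begin{remark}
Since $C_n$ does not depend on the separation, the theorem covers all convex spectra. Let $K$ be a convex body, and use John's theorem to choose $b\in\R^n$ and a linear map $T$ with $b+TB_1\subset K\subset b+T\overline{B_n}$. For $\kE_X$ to be a Riesz sequence in $L^2(K)$ it is necessary that $\Da(T^*X)\le n$ and sufficient that $\Da(T^*X)<1/C_n$.
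\end{remark}

\subsection{Strongly $X$-positive definite functions and translates}

\begin{proof}[Proof of Theorem \ref{schoen}]
(i). We may assume $r(f)<\infty$. Proposition~\ref{crit}(ii) with $\mu=\mu_f$ gives $\rho(X)\le r(f)$, and $\Da(X)\le\rho(X)$.

(iii). By Theorem~\ref{main}, $\rho(X)<r$. So \eqref{RF} holds for the Lebesgue measure on $B_r$. Translating the ball only multiplies the coefficients by unimodular factors, so \eqref{RF} holds for $\mu_f$. If $f(|\cdot|)$ is integrable, then $\mu_f$ has a continuous density that is not identically zero.

(ii). The Bochner measure of $f$ on $\R^{n+1}$ is a mixture of the uniform measures on the spheres $|\xi|=s$, $s\ge0$, with some mixing measure $\nu$. Its projection to $\R^n$ is $\mu_f$. For $s>0$ the uniform measure on the sphere projects to the density
\[
c\,s^{1-n}(s^2-|\xi|^2)^{-1/2}\ge c\,s^{-n}\qquad\text{on }B_s .
\]
Hence $r(f)=\sup\operatorname{supp}\nu$, and $\mu_f$ dominates a positive multiple of the Lebesgue measure on $B_r$ for each $0<r<r(f)$. Now apply (iii).
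\end{proof}

\begin{proof}[Proof of Corollary \ref{transl}]
By Plancherel's theorem the translates are unitarily equivalent to $\kE_X$ in $L^2(\mu)$, where $\mu=|\widehat g(-\xi)|^2d\xi$. The upper Riesz bound holds because $X$ is separated and $\widehat g$ is bounded with compact support. The lower bound is treated as in parts (i) and (iii) above.
\end{proof}

For finite Schoenberg matrices we obtain a bound that does not depend on their size.

\begin{corollary}
Let $f\in\Phi_{n+1}$, $0<\alpha<r(f)/C_n$ and $d,\eta,R_0>0$. There is $\varepsilon>0$ such that $\kS_Y(f)\ge\varepsilon I$ for every finite $d$-separated set $Y\subset\R^n$ with $A(Y;R,\eta)\le\alpha$ for all $R\ge R_0$.
\end{corollary}

\begin{proof}
Otherwise there are such sets $Y_k$ whose least eigenvalues tend to $0$. Translate them so that $Y_k$ is at distance at least $d+2\alpha^{-1}\sum_{l\le k}\#Y_l$ from $Y_1\cup\dots\cup Y_{k-1}$, and let $X$ be their union. A ball of radius $R$ that meets two of the $Y_k$ contains at most $\alpha R$ points of $X$. So $\Da(X)\le\alpha$, which contradicts Theorem~\ref{schoen}(ii).
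\end{proof}

\subsection{Examples}

\begin{example}\label{ovals}
Lines and the planar density do not control $\rho$. Let $L=8m+1$ with a positive integer $m$, and let
\[
\Sigma=\{x\in\R^2:\ \cos(x_1/L)+\cos(x_2/L)=1\}.
\]
This set consists of the translates by $2\pi L\Z^2$ of a strictly convex oval in the square $|x_1|,|x_2|\le\pi L/2$. On the upper half of that oval take the $L$ points with $x_1=1,\dots,L$, and let $X_L$ be their periodic extension. It is $1$-separated, and $D^+(X_L)=O(1/L)$. For small $\eta$ a line passes within $\eta$ of at most two points of each oval. So the density obtained by allowing only lines in Definition~\ref{defD} is $O(1/L)$ as well.

Nevertheless $\rho(X_L)\ge1/8$. The functions $e^{i(k,x)/L}$ with $k\in\Z^2$ and $|k_1|,|k_2|\le m$ span on $\Sigma$ a space of dimension at most $(2m+1)^2-(2m-1)^2=8m<L$, since multiples of the defining function vanish there. Hence some nonzero periodic measure on $X_L$ has zero Fourier coefficients at all these $k$. Its masses form a $(1/8)$-relation, and Proposition~\ref{crit}(ii) gives the claim.
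\end{example}

\begin{example}\label{zeros}
Theorem~\ref{schoen}(ii) does not extend to all of $\Phi_n$. Let $\mu_f$ have a density $w$ proportional to $e^{-|\xi|^2}\sin^2(\pi|\xi|^2)$, so that $r(f)=\infty$, and let $X=2\pi\Z^n$. The left side of \eqref{RF} equals
\[
\int_{[0,1]^n}\Bigl|\sum_kb_ke^{2\pi i(k,\xi)}\Bigr|^2\sum_{l\in\Z^n}w(\xi+l)\,d\xi .
\]
The periodized density is continuous and vanishes at $\xi=0$. So $f$ is not strongly $X$-positive definite, although $w>0$ almost everywhere. In particular, the assumption in Theorem~1.6 of the preprint \cite{GMO}, that the representing measure is equivalent to the Lebesgue measure, is not sufficient for its conclusion. That theorem has not been used here.
\end{example}

\end{document}
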